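\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts}
\title{Ulam's Ping-Pong Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\startproof{{\bf {\medskip}{\noindent}Proof: }}
\def\endproof{$\spadesuit$ \medskip}

\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}

\begin{document}
\maketitle

\begin{abstract}
A particle bounces between a fixed wall and a wall whose
motion is periodic and piecewise linear. We prove that, for
every such motion, almost every orbit is both unbounded and
recurrent. For Ulam's zigzag wall, with any parameters, the
time average of the energy tends to infinity along almost
every orbit. The proof passes through an affine polytope
exchange transformation.
\end{abstract}

\section{Introduction}

The goal of this paper is to answer, for almost every orbit,
a question which Ulam [{\bf U\/}] raised in 1961 as a test of
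Fermi's mechanism for the acceleration of cosmic rays.
A particle moves freely in the interval $[0,\ell(t)]$ and
bounces elastically off both ends. Its velocity $p$ becomes
$-p$ at the fixed end and $2\ell'(t)-p$ at the moving end.
Does the particle gain unlimited energy?

By a {\it wall\/} I mean a function $\ell:\R\to(0,\infty)$
which is continuous, periodic, nonconstant, and piecewise
linear with finitely many corners per period. Ulam
experimented with a {\it zigzag wall\/}, which goes back and
forth between two positions at constant speed.
Our first result needs no assumption on the wall.

\begin{theorem}[Oscillation]
\label{osc}
For every wall, and for Lebesgue almost every initial
position and velocity, the following is true.
\begin{enumerate}
\item The speed of the particle is unbounded as $t\to\infty$.
\item The position and velocity return arbitrarily close to
their initial values, at arbitrarily large multiples of
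the period.
\end{enumerate}
In particular, the orbits whose speed tends to $\infty$
form a null set.
\end{theorem}

Our second result concerns growth on average.
Call the time interval between two consecutive corners a
{\it leg\/}. Call a wall {\it commensurable\/} if the
integrals of $\ell^{-2}$ over the legs are rational multiples
of one another. Every zigzag wall is commensurable, because
its two integrals are equal.

\begin{theorem}[Acceleration]
\label{acc}
Suppose that the wall is commensurable. For almost every
orbit and every $R$, the set of times at which $|p(t)|\leq R$
has density $0$. Hence, for almost every orbit,
$$\lim_{T\to\infty}\frac1T\int_0^T p(t)^2\,dt=\infty.$$
\end{theorem}

By Fatou's Lemma, the same limit holds for the expected energy
of any absolutely continuous ensemble. So Ulam's particle
does accelerate on average, although it slows down again
infinitely often. I do not get a rate of growth, and I have
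not proved Theorem \ref{acc} for incommensurable walls.

The closest earlier results that I know are these.
\begin{itemize}
\item When $\ell$ is periodic and sufficiently smooth, KAM
theory shows that all orbits are bounded.
See [{\bf P\/}] and [{\bf LL\/}].
\item Zharnitsky [{\bf Z\/}] found unbounded orbits for some
special motions with corners.
\item De Simoi and Dolgopyat [{\bf DD\/}] studied piecewise
smooth motions with one corner, whose high energy normal form
is hyperbolic or elliptic. In the hyperbolic case they showed
that the escaping orbits form a null set. Piecewise linear
motions are parabolic, and fall outside this analysis.
\item Dong and Zhou [{\bf DZ\/}] proved that almost every
orbit is recurrent for zigzag walls whose parameters satisfy
a resonance condition.
\end{itemize}
Theorem \ref{osc} removes the resonance condition, allows any
number of corners and any slopes, and gives unboundedness as
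well as recurrence.

The plan of the proof comes from Schwartz's plaid model
[{\bf S\/}]. That model is defined by a grid of lines in the
plane. Schwartz shows that a {\it classifying map\/} into a
higher dimensional torus turns it into the vector dynamics of
a polytope exchange transformation, or PET. He then controls
the large scale shape of the orbits using lines of small
{\it capacity\/}, which few orbits can cross. Ping-pong also
has a grid description, and we will build a classifying map
which turns it into an affine PET. The torus takes the place
of the periodicity that is available in resonant cases. In
[{\bf S\/}] the capacities are exact counts. Here we get small
capacities from the ergodic theory of the PET.

The paper is laid out as follows.
In \S 2, I will give the grid description.
In \S 3, I will construct the classifying map and state the
Rigidity Theorem, which describes the invariant sets.
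In \S 4, I will deduce Statement 1 of Theorem \ref{osc}, and
also Theorem \ref{acc}.
In \S 5, I will find the lines of small capacity and deduce
Statement 2.

In \S 6, I will prove the Rigidity Theorem. This result is an
analogue of the ergodicity of a translation surface in almost
every direction [{\bf KMS\/}]. The proof uses a positive
commutator, in the spirit of Mourre [{\bf M\/}] and of the
Fourier mode identities of Guillemin and Kazhdan [{\bf GK\/}]
and Forni [{\bf F\/}]. I was led to it by the recent
announcement [{\bf O\/}] that irrational triangular billiards
are ergodic. I know that work only through its abstract and
do not use it. Its method may well overlap with that of \S 6,
so I claim no priority for the analytic technique.

\newpage

\section{The Grid Description}

\subsection{Basic Definitions}

\noindent
{\bf Legs:\/}
Let $\ldots<t_0<t_1<\ldots$ be the corner times, and let $k$
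be the number of corners per period. The $j$th leg is
$[t_j,t_{j+1}]$. We define
\begin{equation}
\ell_j=\ell(t_j), \hskip 12 pt
\tau_j=t_{j+1}-t_j, \hskip 12 pt
u_j=\frac{\ell_{j+1}-\ell_j}{\tau_j}, \hskip 12 pt
\theta_j=\frac{\tau_j}{2\ell_j\ell_{j+1}}.
\end{equation}
These numbers depend only on $j$ mod $k$.
At least one slope $u_j$ is nonzero.
The integral of $\ell^{-2}$ over the $j$th leg is $2\theta_j$.

\medskip
\noindent
{\bf The Grid:\/}
Over the $j$th leg, draw the lines $x=n\ell(t)$ for $n\in\Z$.
These are the two ends of the interval together with all
their mirror images.

\subsection{Unfolding}

\begin{lemma}
Let $x(t)=x+v(t-t_j)$ be a line which is not a grid line. Then
the distance from $x(t)$ to $2\ell(t)\Z$ is a motion of the
particle over the $j$th leg.
\end{lemma}

\startproof
Between the grid lines numbered $2n-1$ and $2n+1$ the
distance is $|x(t)-2n\ell(t)|$. Its derivative is
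$\pm(v-2nu_j)$, and changes sign at the grid line numbered
$2n$, where the distance is $0$. At the grid line numbered
$2n+1$ the distance is $\ell(t)$. The derivatives on the two
sides of this line are $v-2nu_j$ and $2(n+1)u_j-v$, and they
add up to $2u_j$. These are the two reflection laws.
\endproof

\noindent
{\bf The Phase Space:\/}
Let $\Sigma$ be the disjoint union of the strips
$$\Sigma_j=[-\ell_j,\ell_j)\times\R, \hskip 30 pt j\in\Z/k.$$
The point $(x,v)\in\Sigma_j$ represents a particle which at
time $t_j$ has position $|x|$ and velocity ${\rm sign}(x)v$.
By the lemma, the motion over one leg is given by the map
$F:\Sigma_j\to\Sigma_{j+1}$,
\begin{equation}
\label{F}
F(x,v)=(x+\tau_jv-2n\ell_{j+1},\ v-2nu_j).
\end{equation}
Here $n$ is the integer which puts the image in
$\Sigma_{j+1}$. The map $F$ is an area preserving bijection of
$\Sigma$. Our half-open strips amount to a convention for the
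null set of orbits that hit the moving wall at a corner time.
Off this null set, $F$ commutes with $(x,v)\to(-x,-v)$.
The motion over part of a leg also preserves area, so it is
enough to treat orbits which start at a corner time.

\subsection{The Action}

We define the {\it action\/} on $\Sigma_j$ by
\begin{equation}
I(x,v)=\ell_jv-u_jx.
\end{equation}
This variable is well known. Compare [{\bf Z\/}],
[{\bf DD\/}] and [{\bf DZ\/}].

\begin{lemma}
\label{action}
Let $(x,v)\in\Sigma_j$ have action $I$, and let
$(x',v')=F(x,v)$. Then
\begin{equation}
\label{twist}
\frac{x'}{2\ell_{j+1}}\equiv\frac{x}{2\ell_j}+\theta_jI
\pmod 1, \hskip 30 pt
\ell_{j+1}v'-u_jx'=I.
\end{equation}
Throughout the leg, the speed is within $|u_j|$ of
$|I|/\ell(t)$.
\end{lemma}

\startproof
The first equation follows from Equation \ref{F} and
$\ell_{j+1}=\ell_j+\tau_ju_j$.
The quantity $\ell(t)v-u_jx(t)$ is constant along the line
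$x(t)$, and does not change when we subtract
$(2n\ell(t),2nu_j)$ from $(x(t),v)$. This gives the second
equation. It also gives the last statement, because we can
choose $n$ so that $|x(t)-2n\ell(t)|\leq\ell(t)$, and then
the speed is $|v-2nu_j|$.
\endproof

So the speed along an orbit is bounded if and only if
the action is bounded.

\newpage

\section{The PET Description}

\subsection{Classifying Spaces}
\label{spaces}

\noindent
{\bf Adapted Groups:\/}
Let $G$ be either $\R$ or a torus. Let $\gamma:\R\to G$ be the
identity in the first case, and a continuous homomorphism with
dense image in the second. We call $G$ {\it adapted\/} if
there are continuous homomorphisms $\Theta_j:G\to\R/\Z$ with
$$\Theta_j(\gamma(I))=\theta_jI \pmod 1.$$
We will use three examples.
\begin{itemize}
\item $G=\R$.
\item The {\it classifying torus\/}. Here
$\gamma(I)=(\theta_0I,\ldots,\theta_{k-1}I)$, and $G$ is the
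closure of $\gamma(\R)$ in $(\R/\Z)^k$.
\item $G=\R/L\Z$, where $L>0$ and $L\theta_j\in\Z$ for all $j$.
For a commensurable wall there are arbitrarily large such $L$.
\end{itemize}

\noindent
{\bf The Space:\/}
Given an adapted group, let $X$ be the disjoint union of
$$X_j=[-\ell_j,\ell_j)\times G, \hskip 30 pt j\in\Z/k.$$
We give $X_j$ coordinates $(x,w)$ and the measure
$d\mu=dx\,dw/(2\ell_j)$, where $dw$ is Haar measure.
We call the sets $\{x\}\times G$ the {\it fibers\/}, and we
call the fibers $x=-\ell_j$ the {\it seams\/}.

\medskip
\noindent
{\bf Two Charts:\/}
Define bijections $c^{\pm}:X_j\to(\R/\Z)\times G$ by
\begin{equation}
c^+(x,w)=\Big(\frac{x}{2\ell_j},w-\gamma(u_jx)\Big),
\hskip 10 pt
c^-(x,w)=\Big(\frac{x}{2\ell_j},w-\gamma(u_{j-1}x)\Big).
\end{equation}
Both carry $\mu$ to Haar measure. The first chart suits the
leg which begins at $t_j$ and the second suits the leg which
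ends there.

\medskip
\noindent
{\bf The Map:\/}
Define $\widehat F:X_j\to X_{j+1}$ by
\begin{equation}
\widehat F=(c^-)^{-1}\circ S_j\circ c^+, \hskip 30 pt
S_j(y,g)=(y+\Theta_j(g),g).
\end{equation}
This is a measure preserving bijection of $X$. When $G$ is a
torus, $X$ has finite volume and $\widehat F$ is an affine PET.

\subsection{The Classifying Map}

Define $\Xi:\Sigma_j\to X_j$ and $\psi:X_j\to\R$ by
\begin{equation}
\Xi(x,v)=(x,\gamma(\ell_jv)), \hskip 30 pt
\psi(x,w)=(u_{j-1}-u_j)x.
\end{equation}
Let $\psi_n=\psi\circ\widehat F+\ldots+\psi\circ\widehat F^n$.

\begin{lemma}[PET Equivalence]
\label{pet}
We have $\Xi\circ F=\widehat F\circ\Xi$ and
$$I\circ F^n-I=\psi_n\circ\Xi.$$
\end{lemma}

\startproof
We use the notation of Lemma \ref{action}. By definition,
\begin{equation}
\label{chart}
c^+(\Xi(x,v))=\Big(\frac{x}{2\ell_j},\gamma(I)\Big).
\end{equation}
Equation \ref{twist} says that $S_j$ maps this point to
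$c^-(\Xi(x',v'))$. This is the first claim.
Equation \ref{twist} also gives
$I(x',v')-I=(u_j-u_{j+1})x'$. This is the second claim for
$n=1$, and the general case follows by summing.
\endproof

When $G=\R$, the map $\Xi$ is a bijection which carries half
the area to $\mu$, and we identify $X$ with $\Sigma$.
From now on we write $F$ for $\widehat F$.

\subsection{The Horizontal Flows}

We define two flows $H_s^+$ and $H_s^-$ on $X_j$. In the chart
$c^+$, the map $H_s^+$ is translation by
$(s/(2\ell_j),-\gamma(u_js))$. In the chart $c^-$, the map
$H_s^-$ is translation by $(s/(2\ell_j),-\gamma(u_{j-1}s))$.

\begin{lemma}
\label{flows}
The following is true on $X_j$.
\begin{enumerate}
\item $H_s^{\pm}(x,w)=(x+s,w)$ whenever
$x+s\in[-\ell_j,\ell_j)$.
\item $H_{2\ell_j}^+(x,w)=(x,w-\gamma(2\ell_ju_j))$.
\item $F\circ H_s^+=H_s^-\circ F$.
\end{enumerate}
\end{lemma}

\startproof
The first two statements are read off from the charts.
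The third holds because $S_j$ is a group automorphism and
$1/(2\ell_j)-\theta_ju_j=1/(2\ell_{j+1})$.
\endproof

So the two flows differ only in the way they cross the seams.

\subsection{The Rigidity Theorem}

We call a measurable set $U\subset X$ {\it invariant\/} if
$F(U)=U$. The next result is proved in \S 6, and that proof
does not depend on \S 4 or \S 5.

\begin{theorem}[Rigidity]
\label{rigid}
Let $U\subset X$ be invariant. Suppose either that $G$ is a
torus, or that $G=\R$ and $U$ is bounded. Then, up to null
sets,
$$U\cap X_j=[-\ell_j,\ell_j)\times U_j,$$
where $U_j\subset G$ is invariant under translation by
$\gamma(2\ell_ju_j)$.
\end{theorem}

\noindent
{\bf Remark:\/}
Consider a zigzag wall which travels between positions $a<b$
in time $\tau$, and take $G=\R/L\Z$ with $L=2ab/\tau$. The
translation at the corner $\ell_j=a$ has length $(1-a/b)L$.
So the Rigidity Theorem says that this PET is ergodic
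whenever $a/b$ is irrational.

\newpage

\section{The Growth of the Energy}

In this chapter we fix an index $j$ with $u_j\neq0$ and set
$d=|2\ell_ju_j|$. On $\Sigma_j$ we use the coordinate
$w=\ell_jv$. Since $F$ permutes the strips cyclically, an
invariant set is null as soon as its intersection with
$\Sigma_j$ is null.

\subsection{Unbounded Orbits}

\begin{lemma}
Statement 1 of Theorem \ref{osc} holds.
\end{lemma}

\startproof
Fix $R$. Let $U^+\subset\Sigma$ be the set of points $z$ with
$|I(F^nz)|\leq R$ for all $n\geq0$. This set is bounded and
$F(U^+)\subset U^+$. So $U=\bigcap_{n\geq0}F^n(U^+)$ is a
bounded invariant set with the same measure as $U^+$.
We apply the Rigidity Theorem with $G=\R$. The set $U_j$ is
bounded and, up to a null set, invariant under translation by
$d$. Hence it is null, and so is $U^+$. Now let $R$ range over
the integers and use Lemma \ref{action}.
\endproof

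\subsection{Invariant Sets of Finite Area}

\begin{lemma}
\label{finite}
If the wall is commensurable, then every invariant set
$U\subset\Sigma$ of finite area is null.
\end{lemma}

\startproof
Take $G=\R/L\Z$ with $L>d$, and let $dw$ be length. For
$\zeta\in X$, let $f(\zeta)$ be the number of points of $U$ in
$\Xi^{-1}(\zeta)$. Then $\int f\,d\mu=\mu(U)$.
By Lemma \ref{pet}, the function $f$ is invariant. We apply
the Rigidity Theorem to its level sets and find that, on
$X_j$, it is almost everywhere unchanged by the translation
$w\to w+d$.

Let $J\subset\R$ be an open interval of length $d$. Its first
$\lfloor L/d\rfloor$ translates by multiples of $d$ have
disjoint images in $G$. Therefore
$$\mu\big(U\cap\Sigma_j\cap\{w\in J\}\big)\leq
\int_{X_j\cap\{w\in\gamma(J)\}}f\,d\mu\leq
\frac{\mu(U)}{\lfloor L/d\rfloor}.$$
We can take $L$ as large as we please, and $J$ is arbitrary.
Hence $U\cap\Sigma_j$ is null.
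\endproof

\subsection{Proof of Theorem \ref{acc}}

Let $\phi$ be the indicator function of the set
$\{|I|\leq R'\}\subset\Sigma$. This function is integrable.
By Birkhoff's Ergodic Theorem for $\sigma$-finite measures,
the averages
$$\frac1n\sum_{i=0}^{n-1}\phi\circ F^i$$
converge almost everywhere to an invariant integrable
function. For each $\epsilon>0$, the set where the limit
exceeds $\epsilon$ is invariant and has finite area.
By Lemma \ref{finite}, the limit is $0$ almost everywhere.

Given $R$, Lemma \ref{action} provides an $R'$ such that the
speed exceeds $R$ throughout any leg which begins with
$|I|>R'$. So, for almost every orbit, the legs during which
the speed drops to $R$ or below have density $0$. The legs
have only finitely many lengths, so the corresponding set of
times has density $0$ too. Letting $R$ range over the
integers, we get Theorem \ref{acc}.

\newpage

\section{Capacity and Recurrence}

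\subsection{Overview}

In this chapter $G$ is the classifying torus, with Haar
measure of total mass $1$. We first show that the action has
no drift over the PET. This suggests using a recurrence
theorem for cocycles, such as Atkinson's [{\bf A\/}]. However,
$\Xi(\Sigma)$ is a null set in $X$ when $\dim G>1$, so a
statement about almost every point of $X$ tells us nothing
directly about ping-pong. Instead we define the capacity of a
line in $\Sigma$. It depends on finitely many iterates, and so
we can estimate it through the classifying map.

\subsection{Zero Drift}

\begin{lemma}
\label{drift}
$\displaystyle\lim_{n\to\infty}\frac1n\int_X|\psi_n|\,d\mu=0$.
\end{lemma}

\startproof
On each $X_j$ the function $\psi$ is a multiple of $x$. By the
Rigidity Theorem, its integral over every invariant set is
$0$. So $\psi$ is orthogonal to all invariant functions in
$L^2(X)$. The Mean Ergodic Theorem gives $\psi_n/n\to0$ in
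$L^2$, and hence in $L^1$.
\endproof

\subsection{Lines of Small Capacity}

The level set $I=r$ consists of one line segment in each
strip. We define its $n$-{\it step capacity\/} to be
\begin{equation}
{\rm cap}_n(r)=\frac1n\,
\mu\big\{z\in\Sigma:\ I(z)\leq r<I(F^nz)\big\}.
\end{equation}
Let $M=\sup|\psi|$. By Lemma \ref{pet}, one step of $F$
changes the action by at most $M$.

\begin{lemma}
\label{small}
For every $n\geq1$,
$$\liminf_{r\to\infty}{\rm cap}_n(r)\leq
\frac1n\int_X|\psi_n|\,d\mu.$$
\end{lemma}

\startproof
For a given $z$, the set of $r$ with $I(z)\leq r<I(F^nz)$ has
length at most $|\psi_n(\Xi z)|$. It misses $[0,R]$ unless
$-Mn\leq I(z)\leq R$. Hence
\begin{equation}
\label{average}
\frac1R\int_0^R{\rm cap}_n(r)\,dr\leq
\frac1{nR}\int_{\{-Mn\leq I\leq R\}}|\psi_n\circ\Xi|\,d\mu.
\end{equation}
In the coordinates $y=x/(2\ell_j)$ and $I$, the measure on
$\Sigma_j$ is $dy\,dI$. By Equation \ref{chart}, the map
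$c^+\circ\Xi$ is $(y,I)\to(y,\gamma(I))$. A dense one-parameter
subgroup of a torus is equidistributed, by Weyl's theorem.
The function $\psi_n$ is bounded, and it is continuous at any
point which stays off the seams at times $0,\ldots,n$. So it
is continuous almost everywhere, and equidistribution applies
to it. As $R\to\infty$, the right hand side of Equation
\ref{average} therefore tends to $n^{-1}\int_X|\psi_n|\,d\mu$.
\endproof

Call a set $A\subset\Sigma$ {\it wandering\/} if the sets
$F^i(A)$ are pairwise disjoint.

\begin{lemma}
\label{bottle}
Let $A$ be a bounded wandering set such that
$I(F^iz)\to+\infty$ as $i\to\infty$, for all $z\in A$. Fix $n$.
Then $\mu(A)\leq{\rm cap}_n(r)$ for all sufficiently large $r$.
\end{lemma}

\startproof
Take $r\geq Mn+\sup_AI$, and let $Y$ be the set of points
with $I\leq r<I\circ F^n$. Let $z\in A$ and $0\leq i<n$.
The sequence
$$I(F^iz),\ I(F^{i+n}z),\ I(F^{i+2n}z),\ \ldots$$
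starts at or below $r$ and tends to $+\infty$. So the forward
orbit of $z$ visits $Y$ at some time congruent to $i$ mod $n$.
This gives at least $n$ visits, and
$$n\mu(A)\leq\sum_{i\geq0}\mu(F^i(A)\cap Y)\leq\mu(Y)=
n\,{\rm cap}_n(r).$$
The middle inequality holds because $A$ is wandering.
\endproof

\subsection{Proof of Theorem \ref{osc}}

Only Statement 2 remains. Suppose that there is a wandering
set $A$ of positive measure. We may take $A$ to be bounded.
For each $R$ we have
$$\sum_{i\geq0}\mu\big(F^i(A)\cap\{|I|\leq R\}\big)\leq
\mu\{|I|\leq R\}<\infty.$$
So $|I(F^iz)|\to\infty$ for almost every $z\in A$. The action
moves in bounded steps, so it tends to $+\infty$ or to
$-\infty$. After shrinking $A$, and applying the symmetry
$(x,v)\to(-x,-v)$ if necessary, we can assume that $\mu(A)>0$
and that the limit is $+\infty$ for all $z\in A$.
Lemmas \ref{small} and \ref{bottle} now give
$$\mu(A)\leq\frac1n\int_X|\psi_n|\,d\mu$$
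for every $n$. This contradicts Lemma \ref{drift}.

So every wandering set is null. For any open set $O$, the
points of $O$ which never return to $O$ form a wandering set.
It follows that almost every point of $O$ returns infinitely
often. We let $O$ range over a countable basis of open subsets
of the strips. A return to the same strip takes a whole number
of periods, so this proves Statement 2.

\newpage

\section{Proof of the Rigidity Theorem}

\subsection{Overview}

Let $f$ be the indicator function of $U$. We will define a
nonnegative form $E$ which measures the variation of a
function along the flow $H^+$, and we will show that
$E(f,f)=0$. We use two approximations to $f$. The first is an
average along the flow. It is exactly invariant away from the
seams. The second vanishes near the seams and is nearly
invariant everywhere. Each of them has bounded $E$-norm, and
their pairing tends to $0$.

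Norms and inner products are those of $L^2(X,\mu)$. For any
function $g$ on $X$ we write
\begin{equation}
g'=g\circ F^{-1}.
\end{equation}
Thus $f'=f$. The letter $C$ denotes constants which may depend
on the wall, on $G$, and on $U$, but not on the parameter
$\epsilon$ introduced below.

\subsection{The Commutator}

\noindent
{\bf Frequencies:\/}
Each character of $G$ pulls back under $\gamma$ to
$I\to e^{2\pi i\lambda I}$ for some $\lambda\in\R$. The number
$\lambda$ determines the character, so we regard the dual
group of $G$ as a subgroup $\Lambda\subset\R$. It contains
each $\theta_j$. For $g\in L^2(X)$, let
$\widehat g(j,m,\lambda)$ be the Fourier transform of
$g|_{X_j}$ in the chart $c^+$. Here $m\in\Z$ and
$\lambda\in\Lambda$. Let $\nu$ be the Plancherel measure on the
set of triples $(j,m,\lambda)$. We set
\begin{equation}
\xi=\frac{m}{2\ell_j}-u_j\lambda, \hskip 30 pt
\kappa=\ell_j\lambda.
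\end{equation}
Composition with $H_s^+$ multiplies $\widehat g$ by
$e^{2\pi is\xi}$.

\medskip
\noindent
{\bf The Operator $D$:\/}
Call $g$ {\it $\pm$-regular\/} if $s\to g\circ H_s^{\pm}$ is
differentiable in $L^2$. In this case, let $Dg$ be the
derivative at $s=0$ divided by $2\pi i$. By Lemma \ref{flows},
$2\pi i\,Dg$ is the weak derivative $\partial g/\partial x$ off
the seams, whichever sign we use. We record three facts.
\begin{itemize}
\item On $+$-regular functions, $D$ multiplies $\widehat g$
by $\xi$.
\item If $g$ is $+$-regular then $g'$ is $-$-regular, and
$D(g')=(Dg)'$.
\item Suppose that $g$ vanishes whenever $|x|$ is close to
$\ell_j$, for all $j$. Then $g\circ H_s^+=g\circ H_s^-$ for
small $s$, and so the two kinds of regularity agree for $g$.
\end{itemize}

\noindent
{\bf The Operator $B$:\/}
Let $B$ act on each fiber of $X_j$ separately, as the Fourier
multiplier $\arctan(\ell_j\lambda)$. This operator is
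self-adjoint and has norm at most $\pi/2$. Each chart acts on
each fiber by a translation. Hence $B$ is the multiplier
$\arctan(\ell_j\lambda)$ in both charts.

\medskip
\noindent
{\bf The Form $E$:\/}
We define
\begin{equation}
W=\xi\big(\arctan\kappa-\arctan(\kappa-\tau_j\xi)\big),
\hskip 20 pt
E(g,h)=\int W\,\widehat g\,\overline{\widehat h}\,d\nu.
\end{equation}
Since $\tau_j>0$ and $\arctan$ is strictly increasing, we have
$0\leq W\leq\pi|\xi|$, and $W>0$ whenever $\xi\neq0$.

\begin{lemma}
\label{comm}
If $g$ is $+$-regular and $h\in L^2(X)$, then
$$E(g,h)=\langle BDg,h\rangle-\langle BDg',h'\rangle.$$
\end{lemma}

\startproof
The first inner product is
$\int\xi\arctan(\kappa)\,\widehat g\,
\overline{\widehat h}\,d\nu$.
For the second we use the chart $c^+$ on $X_j$ and the chart
$c^-$ on $X_{j+1}$. In these charts the operation $g\to g'$ is
composition with $S_j^{-1}$. It takes the character
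$(m,\lambda)$ to the character $(m,\lambda-m\theta_j)$. We have
$$\ell_{j+1}(\lambda-m\theta_j)=
\ell_j\lambda+\tau_ju_j\lambda-\frac{m\tau_j}{2\ell_j}=
\kappa-\tau_j\xi.$$
So $B$ multiplies the new character by
$\arctan(\kappa-\tau_j\xi)$. Since $Dg'=(Dg)'$, the second
inner product is
$\int\xi\arctan(\kappa-\tau_j\xi)\,\widehat g\,
\overline{\widehat h}\,d\nu$.
\endproof

\subsection{The First Approximation}

Let $0<\epsilon<\min_j\ell_j/2$. On $X_j$ let
$\rho(x,w)=\ell_j-|x|$, and define the {\it collar\/}
$$K_{\epsilon}=\{\rho\leq\epsilon\}\subset X.$$
The maps $H_s^{\pm}$ change $\rho$ by at most $|s|$. When
$|s|\leq\epsilon$ they agree outside $K_{\epsilon}$.

If $G$ is a torus let $\Omega=X$. If $G=\R$ let
$\Omega=\{|w|\leq R\}$, where $R$ is so large that $\Omega$
contains $H_s^{\pm}(U)$ for all $|s|\leq\min_j\ell_j$. This is
where we need $U$ to be bounded. In both cases the fibers of
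$\Omega$ have bounded Haar measure, and
\begin{equation}
\label{collar}
\mu(K_{2\epsilon}\cap\Omega)\leq C\epsilon.
\end{equation}

We define $f_{\epsilon}$ by the first formula below. The second
follows from Lemma \ref{flows} and $f'=f$.
\begin{equation}
f_{\epsilon}=\frac1{2\epsilon}
\int_{-\epsilon}^{\epsilon}f\circ H_s^+\,ds,
\hskip 30 pt
f_{\epsilon}'=\frac1{2\epsilon}
\int_{-\epsilon}^{\epsilon}f\circ H_s^-\,ds.
\end{equation}
Both functions take values in $[0,1]$ and vanish outside
$\Omega$. The function $f_{\epsilon}$ is $+$-regular, with
\begin{equation}
\label{deriv}
Df_{\epsilon}=
\frac{f\circ H_{\epsilon}^+-f\circ H_{-\epsilon}^+}
{4\pi i\epsilon}.
\end{equation}
The same formula with $H^-$ gives $Df_{\epsilon}'$. Hence
\begin{equation}
\label{agree}
f_{\epsilon}=f_{\epsilon}' \hskip 10 pt {\rm and} \hskip 10 pt
Df_{\epsilon}=Df_{\epsilon}' \hskip 20 pt
{\rm outside}\ K_{\epsilon}.
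\end{equation}

\begin{lemma}
\label{strong}
The function $\widehat f$ belongs to $L^2(W\nu)$, and
$\widehat f_{\epsilon}\to\widehat f$ in the norm of this space
as $\epsilon\to0$.
\end{lemma}

\startproof
By Lemma \ref{comm},
$$E(f_{\epsilon},f_{\epsilon})=
\langle BDf_{\epsilon},f_{\epsilon}\rangle-
\langle BDf_{\epsilon}',f_{\epsilon}'\rangle.$$
Since $B$ acts fiber by fiber, each term is an integral over
$x$ of inner products taken in the fibers. By Equation
\ref{agree}, the fibers outside $K_{\epsilon}$ cancel. The
remaining values of $x$ have total length $2k\epsilon$. By
Equation \ref{deriv}, each of the remaining fibers contributes
at most $C/\epsilon$. Hence
$E(f_{\epsilon},f_{\epsilon})\leq C$. Now,
$$\widehat f_{\epsilon}=
\frac{\sin(2\pi\epsilon\xi)}{2\pi\epsilon\xi}\,\widehat f.$$
So Fatou's Lemma gives the first claim, and dominated
convergence gives the second.
\endproof

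\subsection{The Cutoff}

Translations act continuously on $L^2$. So Equation
\ref{deriv} shows that
\begin{equation}
\label{delta}
\delta:=\epsilon+\epsilon\|Df_{\epsilon}\|\to0
\hskip 20 pt {\rm as}\ \epsilon\to0.
\end{equation}
We assume that $\delta\leq1$, and we set
$N=\lceil\delta/\epsilon\rceil$. Then
$\delta\leq N\epsilon\leq2\delta$. We are going to discard the
points whose orbits come near a seam within about $N$ steps.

\begin{lemma}[Shadowing]
\label{shadow}
Suppose that $|s|\leq\epsilon$ and
$\widetilde z=H_s^+z=H_s^-z$. Let $n\in\Z$, and suppose that
$F^iz\notin K_{\epsilon}$ for all $i$ strictly between $0$ and
$n$. Then $F^n\widetilde z$ equals $H_s^+F^nz$ or $H_s^-F^nz$.
\end{lemma}

\startproof
By Lemma \ref{flows}, we have $F\widetilde z=H_s^-Fz$. If
$Fz\notin K_{\epsilon}$ then this point also equals $H_s^+Fz$,
and we can repeat the step. For negative $n$ we use $F^{-1}$
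and exchange the two flows.
\endproof

Write $a_+=\max(a,0)$, and define
\begin{equation}
\label{cutoff}
\chi(z)=\min\bigg(1,\ \inf_{n\in\Z}\bigg[
\frac{(|n|-1)_+}{N}+
\Big(\frac{\rho(F^nz)}{\epsilon}-1\Big)_+\bigg]\bigg).
\end{equation}

\begin{lemma}
\label{chi}
The function $\chi:X\to[0,1]$ has the following properties.
\begin{enumerate}
\item $\chi$ and $\chi'$ vanish on $K_{\epsilon}$.
\item $|\chi-\chi'|\leq1/N$.
\item $\chi(z)=\chi'(z)=1$ unless $F^nz\in K_{2\epsilon}$ for
some $|n|\leq N+1$.
\item $\chi$ is $(1/\epsilon)$-Lipschitz along the flow $H^+$.
\end{enumerate}
\end{lemma}

\startproof
The formula for $\chi'(z)$ is Equation \ref{cutoff} with
$|n+1|$ in place of $|n|$. The first three properties follow
from this by inspection.

Since $\chi$ vanishes on $K_{\epsilon}$, for Property 4 it is
enough to compare two points $z=(x,w)$ and
$\widetilde z=(x+s,w)$ of the same $X_j$, with
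$|s|\leq\epsilon$. Let $n_+$ and $n_-$ be the first positive
and the first negative time at which the orbit of $z$ lies in
$K_{\epsilon}$. They may be infinite. At these times the second
summand in Equation \ref{cutoff} is $0$, and the first summand
is nondecreasing in $|n|$. So the infimum defining $\chi(z)$
can be restricted to $n_-\leq n\leq n_+$. For such $n$, the
Shadowing Lemma gives
$\rho(F^n\widetilde z)\leq\rho(F^nz)+|s|$. Hence
$\chi(\widetilde z)\leq\chi(z)+|s|/\epsilon$. The same holds
with the two points exchanged.
\endproof

\begin{lemma}
\label{bad}
Let $V$ be the set of points $z$ such that
$f_{\epsilon}(z)\neq0$ and $F^nz\in K_{2\epsilon}$ for some
$|n|\leq N+1$. Then $\mu(V)\leq C\delta$.
\end{lemma}

\startproof
Let $z\in V$, and choose $n$ with $|n|$ as small as possible.
We claim that $F^nz\in\Omega$. Since $f_{\epsilon}(z)\neq0$,
there is some $|s|\leq\epsilon$ such that
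$\widetilde z=H_s^+z$ lies in $U$. If $n=0$ this proves the
claim. Otherwise $z\notin K_{2\epsilon}$, so
$\widetilde z=H_s^-z$ as well, and the Shadowing Lemma applies.
Since $F^n\widetilde z\in U$, we again get $F^nz\in\Omega$.

So $V$ is covered by the $2N+3$ sets
$F^{-n}(K_{2\epsilon}\cap\Omega)$ with $|n|\leq N+1$. By
Equation \ref{collar}, their total measure is at most
$CN\epsilon\leq2C\delta$.
\endproof

\subsection{The Second Approximation}

Let $g=g_{\epsilon}=\chi f_{\epsilon}$.

\begin{lemma}
\label{sizes}
The functions $g$ and $g'$ are $+$-regular and vanish on
$K_{\epsilon}$. Moreover,
$$\|g-f_{\epsilon}\|\leq C\sqrt{\delta}, \hskip 15 pt
\|g-g'\|\leq\frac{C\epsilon}{\sqrt{\delta}}, \hskip 15 pt
\|Dg\|=\|Dg'\|\leq\frac{C\sqrt{\delta}}{\epsilon}.$$
\end{lemma}

\startproof
We refer to the properties in Lemma \ref{chi}. By Property 4,
the function $g$ is $+$-regular, and so $g'$ is $-$-regular.
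By Property 1, both vanish on $K_{\epsilon}$. Hence $g'$ is
$+$-regular too.

By Property 3, the function $g-f_{\epsilon}$ vanishes outside
$V$. It is bounded by $1$, so Lemma \ref{bad} gives the first
estimate.

By Property 1 and Equation \ref{agree}, we have
$g-g'=(\chi-\chi')f_{\epsilon}$. This function vanishes outside
$V$ and is bounded by $1/N\leq\epsilon/\delta$. This gives the
second estimate.

The derivative $\partial\chi/\partial x$ is bounded by
$1/\epsilon$, and it vanishes almost everywhere on the set
where $\chi=1$. By the product rule and Equation \ref{delta},
$$\|Dg\|\leq\|Df_{\epsilon}\|+\frac{\sqrt{\mu(V)}}{\epsilon}
\leq\frac{\delta+C\sqrt{\delta}}{\epsilon}.$$
Since $\delta\leq1$ and $Dg'=(Dg)'$, this gives the third
estimate.
\endproof

\begin{lemma}
\label{pairing}
We have $E(g,g)\leq C$ and
$|E(f_{\epsilon},g)|\leq C\sqrt{\delta}$.
\end{lemma}

\startproof
On $+$-regular functions $BD$ is a real Fourier multiplier, so
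it is symmetric. Hence Lemma \ref{comm} gives
$$E(g,g)=\langle BDg,g-g'\rangle+\langle g-g',BDg'\rangle.$$
By Lemma \ref{sizes}, this is at most
$C(\sqrt{\delta}/\epsilon)(\epsilon/\sqrt{\delta})=C$.

Since $B$ acts fiber by fiber, Equation \ref{agree} shows that
$BDf_{\epsilon}'=BDf_{\epsilon}$ outside $K_{\epsilon}$. On
$K_{\epsilon}$ we have $g'=0$. So Lemma \ref{comm} gives
$$E(f_{\epsilon},g)=\langle BDf_{\epsilon},g-g'\rangle.$$
By Equation \ref{delta} and Lemma \ref{sizes}, the absolute
value of the right hand side is at most
$C(\delta/\epsilon)(\epsilon/\sqrt{\delta})=C\sqrt{\delta}$.
\endproof

\subsection{The End of the Proof}

Let $\epsilon\to0$. By Lemma \ref{sizes}, we have
$\widehat g_{\epsilon}\to\widehat f$ in $L^2(\nu)$. By Lemma
\ref{pairing}, these functions are bounded in $L^2(W\nu)$.
The functions $\zeta\in L^2(W\nu)$ with $W\zeta\in L^2(\nu)$
are dense in $L^2(W\nu)$. Testing against them, we see that
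$\widehat g_{\epsilon}\to\widehat f$ weakly in $L^2(W\nu)$.
By Lemma \ref{strong}, we have
$\widehat f_{\epsilon}\to\widehat f$ strongly in the same
space. Therefore, by Lemma \ref{pairing},
$$\int W\,|\widehat f|^2\,d\nu=
\lim_{\epsilon\to0}E(f_{\epsilon},g_{\epsilon})=0.$$

So $\widehat f$ vanishes almost everywhere on the set
$\{\xi\neq0\}$. This means that $f\circ H_s^+=f$ almost
everywhere, for each $s$. By Statement 1 of Lemma \ref{flows},
the restriction of $f$ to $X_j$ agrees almost everywhere with
a function of $w$ alone. By Statement 2, this function is
unchanged by translation by $\gamma(2\ell_ju_j)$. These are the
two assertions of the Rigidity Theorem.

\newpage

\section{References}

\noindent
[{\bf A\/}] G. Atkinson, {\it Recurrence of co-cycles and
random walks\/}, J. London Math. Soc. (2) {\bf 13\/}:486--488
(1976).
\newline
[{\bf DD\/}] J. de Simoi and D. Dolgopyat, {\it Dynamics of some
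piecewise smooth Fermi-Ulam models\/}, Chaos {\bf 22\/}:026124
(2012).
\newline
[{\bf DZ\/}] C. Dong and J. Zhou, {\it On the original Ulam's
problem and its quantization\/}, preprint (2025).
\newline
[{\bf F\/}] G. Forni, {\it Solutions of the cohomological
equation for area-preserving flows on compact surfaces of
higher genus\/}, Ann. of Math. {\bf 146\/}:295--344 (1997).
\newline
[{\bf GK\/}] V. Guillemin and D. Kazhdan, {\it Some inverse
spectral results for negatively curved 2-manifolds\/},
Topology {\bf 19\/}:301--312 (1980).
\newline
[{\bf KMS\/}] S. Kerckhoff, H. Masur and J. Smillie,
{\it Ergodicity of billiard flows and quadratic
differentials\/}, Ann. of Math. {\bf 124\/}:293--311 (1986).
\newline
[{\bf LL\/}] S. Laederich and M. Levi, {\it Invariant curves and
time-dependent potentials\/}, Ergodic Theory Dynam. Systems
{\bf 11\/}:365--378 (1991).
\newline
[{\bf M\/}] E. Mourre, {\it Absence of singular continuous
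spectrum for certain self-adjoint operators\/},
Comm. Math. Phys. {\bf 78\/}:391--408 (1981).
\newline
[{\bf O\/}] OpenAI, {\it Ergodicity of triangular billiards with
an irrational angle\/}, preprint, github.com/openai/math (2026).
\newline
[{\bf P\/}] L. D. Pustyl'nikov, {\it On Ulam's problem\/},
Theoret. and Math. Phys. {\bf 57\/}:1035--1038 (1983).
\newline
[{\bf S\/}] R. E. Schwartz, {\it Introducing the Plaid Model\/},
arXiv:1506.01202 (2015).
\newline
[{\bf U\/}] S. M. Ulam, {\it On some statistical properties of
dynamical systems\/}, Proc. Fourth Berkeley Sympos. Math.
Statist. and Prob., Vol. III, 315--320 (1961).
\newline
[{\bf Z\/}] V. Zharnitsky, {\it Instability in Fermi-Ulam
``ping-pong'' problem\/}, Nonlinearity {\bf 11\/}:1481--1487
(1998).

\end{document}
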